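\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{openproblem}[theorem]{Open Problem}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\dF}{d_{\mathrm F}}
\newcommand{\ddF}{d_{\mathrm{dF}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\bend}{bend}

\title{$O(\log m)$-Approximate Nearest Neighbors under\\ Fr\'echet Distance in Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

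\begin{document}
\maketitle

\begin{abstract}
We show how to store $n$ polygonal curves with at most $m$ vertices in $\R^d$,
for fixed $d$, so that an $O(\log m)$-approximate nearest neighbor of a query
curve with $k$ vertices is found in $(km)^{O(1)}\log^2 n$ time. The space is
$n^{1+\eps}m^{O(1)}$ for any constant $\eps>0$. The data structure is
deterministic, applies to the continuous and the discrete Fr\'echet distance, and
needs no assumption on the curves. To our knowledge, the best previous factor
with polynomial space and sublinear query time was $O(m)$, and a logarithmic
factor required space exponential in $\sqrt m$.

The construction starts from the idea of Liu and Wang~\cite{LW26} that a
surrogate for a curve should not be converted back into a subcurve of the input.
We build surrogates by $O(\log m)$ rounds of concatenation, where such a
conversion would double the error in every round. A greedy selection keeps the
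number of surrogates polynomial at a constant additive loss per round. When the
selection fails, it exposes a function that splits the data set.
\end{abstract}

%======================================================================
\section{Introduction}\label{sec:intro}
%======================================================================

The \emph{Fr\'echet distance} compares two curves by traversing both from
beginning to end and recording the largest separation that cannot be avoided.
For polygonal curves $P,Q:[0,1]\to\R^d$, the \emph{continuous} distance is
\[
  \dF(P,Q)=\min_{a,b}\ \max_{s\in[0,1]}\norm{P(a(s))-Q(b(s))},
\]
where $a$ and $b$ range over the nondecreasing surjections of $[0,1]$ onto
itself. For vertex sequences $P=\langle p_1,\dots,p_m\rangle$ and
$Q=\langle q_1,\dots,q_k\rangle$, the \emph{discrete} distance is
\[
  \ddF(P,Q)=\min_C\ \max_{(i,j)\in C}\norm{p_i-q_j},
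\]
where $C$ ranges over the paths from $(1,1)$ to $(m,k)$ with steps $(1,0)$,
$(0,1)$ and $(1,1)$. Both can be computed in near-quadratic
time~\cite{AG95,EM94}.

We study searching under these distances. A set $\cP$ of $n$ curves, each with at
most $m$ vertices, is given for preprocessing. A \emph{$c$-approximate nearest
neighbor} of a query curve $Q$ is a curve of $\cP$ whose distance to $Q$ is at
most $c$ times the smallest such distance. The parameter $m$ plays the role of
the dimension in other proximity problems. The basic question, which goes back to
Indyk~\cite{Ind02}, is how small $c$ can be when the space is polynomial in $n$
and $m$, and the query time is polynomial in the curve lengths and sublinear
in~$n$.

\paragraph{Structures of exponential size.}
Indyk~\cite{Ind02} obtained the factor $O(\log m+\log\log n)$ for the discrete
distance over a finite metric space, using space exponential in $\sqrt m$. He
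also showed that $\sqrt m$ can be lowered to $m^{1/t}$ if the factor is raised to
the power $t-1$. Emiris and Psarros~\cite{EP18} and Filtser, Filtser, and
Katz~\cite{FFK23} reached factors arbitrarily close to $1$ with space exponential
in $m$. For the continuous distance, small constant factors were obtained on the
line by Driemel and Psarros~\cite{DP21} and by Bringmann, Driemel, Nusser, and
Psarros~\cite{BDNP22}, and in higher dimensions by Cheng and Huang~\cite{CH23}.
These structures are exponential in the length of the query.

\paragraph{Lower bounds.}
Under the Orthogonal Vectors Hypothesis, polynomial preprocessing and strongly
sublinear queries cannot give a constant factor below $2$ on the line, or below
$3$ in the plane~\cite{BDNP22}. In addition, bounded subsets of $\ell_\infty^m$
embed isometrically into curves with $O(m)$ vertices. For $\ell_\infty^m$,
Indyk~\cite{Ind01} achieved the factor $O(\log\log m)$ in polynomial space, and
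Andoni, Croitoru, and P\u{a}tra\c{s}cu~\cite{ACP08} proved it optimal for
decision trees.

\paragraph{Structures of polynomial size.}
The locality-sensitive hashing of Driemel and Silvestri~\cite{DS17} gives the
factor $O(m)$ for the discrete distance in near-linear space. Their trade-off
improves this to $O(m/t)$ at the price of a factor $m^{O(t)}$ in space and query
time. Driemel and Psarros~\cite{DP21} gave a linear factor for the continuous
distance on the line. We know of no earlier polynomial-size structure with a
factor $o(m)$ for unrestricted $m$ and $n$.

\paragraph{Surrogates and data-dependent partitions.}
Our proof combines two lines of work. Cheng, Huang, and Zhang~\cite{CHZ25}
approximated the distance of a single pair of curves in strongly subquadratic
time by replacing pieces of one curve with nearby \emph{surrogates}. Liu and
Wang~\cite{LW26} lowered the factor from about $7$ to about $5$. They use
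auxiliary curves as surrogates directly, which saves the triangle inequality
spent on returning to a subcurve of the input.

The second line builds search trees from a dichotomy: a point set either has a
dense ball or can be cut well. We use Indyk's version for
$\ell_\infty$~\cite{Ind01}; see~\cite{ANNRW18} for a general theory. Recursion
over substrings has been used for nearest neighbors under edit distance by
Indyk~\cite{Ind04} and by Ostrovsky and Rabani~\cite{OR07}, with a multiplicative
loss per level. Andoni and Nosatzki~\cite{AN25} obtained a polylogarithmic factor
for edit distance through data-dependent average embeddings. Theirs is the
closest analogue of our result for another distance.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
Variant & Factor & Space & Query time & Reference\\
\midrule
Discrete, metric $\mathcal M$ & $O(\log m+\log\log n)$
  & $(m|\mathcal M|)^{O(\sqrt m)}n^{O(1)}$ & $(m\log n)^{O(1)}$ & \cite{Ind02}\\
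Discrete & $1+\gamma$ & $2^{O(m)}n$ & $\widetilde O(m)$ & \cite{FFK23}\\
Continuous & $3+\gamma$ & $(mn)^{O(m)}$
  & $\widetilde O(m(mn)^{1/2+\gamma})$ & \cite{CH23}\\
\midrule
Discrete & $O(m)$ & $\widetilde O(nm)$ & $\widetilde O(m)$ & \cite{DS17}\\
Continuous, $d=1$ & $O(m)$ & $\widetilde O(nm)$ & $\widetilde O(m)$ & \cite{DP21}\\
\midrule
Continuous & $O(\log m)$ & $n^{1+\eps}m^{O(1)}$ & $m^{O(1)}\log^2n$
  & Thm.~\ref{thm:cont-main}\\
Discrete & $O(\log m)$ & $n^{1+\eps}m^{O(1)}$ & $m^{O(1)}\log^2n$
  & Thm.~\ref{thm:disc-main}\\
\bottomrule
\end{tabular}
\caption{Selected proximity structures for queries with at most $m$ vertices and
constant $d,\gamma,\eps$. Earlier bounds are quoted for a fixed search radius.
The notation $\widetilde O$ hides factors polylogarithmic in $nm$.}
\end{table}

\paragraph{Our results.}
We prove that polynomial space suffices for a logarithmic factor. For every
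$\eps\in(0,1]$ and fixed $d$, we give deterministic structures for both distances
with
\[
  \text{factor }O(\eps^{-1}\log m),\qquad
  \text{space }(m/\eps)^{O(1)}n^{1+\eps}\log^2n,\qquad
  \text{query time }(km/\eps)^{O(1)}\log^2n .
\]
The query length $k$ need not be known in advance, and no bound depends on edge
lengths or on the spread of the input. The exponents do not depend on $\eps$, so
the choice $\eps=1/\log n$ gives the factor $O(\log m\log n)$ in space
$n(m\log n)^{O(1)}$. For the discrete distance the dimension may also grow. In
$\ell_\infty^d$ the factor is $O(\eps^{-1}\log(md))$, and the overhead is
polynomial in $d$. The polynomials have large degree, which we have not tried to
reduce.

Section~\ref{sec:overview} explains the construction informally.
Section~\ref{sec:prelim} sets up the search tree, and Section~\ref{sec:dict}
constructs the surrogates. Sections~\ref{sec:cont} and~\ref{sec:disc} treat the
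continuous and the discrete distance. Section~\ref{sec:discussion} describes the
gap that remains.

%======================================================================
\section{Overview}\label{sec:overview}
%======================================================================

Fix the search radius to be $1$. Each node of our search tree holds a set $S$ of
curves and makes progress in one of two ways. If an $m^{-O(1)}$ fraction of $S$
lies in a ball of radius $O(\log m)$, then one distance computation either
answers the query or rules out the whole ball. Alternatively, suppose we have an
efficiently computable Lipschitz function that is large on an $m^{-O(1)}$
fraction of $S$ and small on most of $S$. Then we can branch on its value,
storing the curves near the threshold on both sides. The task is to show that one
of the two is always available. In $\ell_\infty^m$ it is enough to try the
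coordinates. Curves have no fixed coordinates, because the alignment changes from
one pair of curves to the next.

\paragraph{Dictionaries of surrogates.}
We try to construct the ball. Suppose that short pieces of most curves in $S$ are
within distance $r$ of members of a small dictionary. Pieces of twice the length
are then within the same distance $r$ of concatenations of two members. After
$O(\log m)$ rounds the pieces are whole curves, and the most frequently used
member is the center of the ball. However, each round squares the size of the
dictionary, so it has to be thinned out.

One could thin it by replacing each concatenation with a nearby subcurve of one
of a few reference curves from $S$. This changes the error from $r$ to about
$2r$, and $\log_2m$ rounds lead to a factor linear in $m$. It is the same kind of
conversion that Liu and Wang~\cite{LW26} remove from the algorithm for two
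curves. There it costs a constant, while here it would compound. We therefore
keep the concatenations themselves, although they need not occur in any input
curve, and only choose which of them to retain.

\paragraph{Selecting by gain.}
The \emph{gain} of a candidate $Z$ on a curve $P$ is the largest amount by which
adding $Z$ would bring the dictionary closer to some subcurve of $P$. We add a
candidate whenever it gains at least $1$ on more than a $1/K$ fraction of $S$,
where $K$ is polynomial in $m$. A potential argument stops this after $K^2$
additions, so every round has at most $K^4$ candidates.

The central observation is that the gain is itself a Lipschitz function of $P$.
If a rejected candidate gains more than a suitable constant on a $K^{-5}$
fraction of $S$, we branch on its gain. If none does, a union bound shows that,
for nearly all curves, the retained candidates are as good as the full list up to
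an additive constant. The error therefore grows by a constant per round.

\paragraph{The first dictionary.}
The process starts from the segments between polynomially many \emph{landmarks}.
For the discrete distance, the landmarks come from quantiles of the vertex
coordinates. For the continuous distance this is not enough, since a vertex can
slide far along a nearly straight stretch without changing the curve much. We
show instead that, unless we can branch, most curves pass near a landmark
wherever they bend noticeably. The landmark is located one coordinate at a time.

%======================================================================
\section{Preliminaries}\label{sec:prelim}
%======================================================================

We work on the real RAM and use the $\ell_\infty$ norm on $\R^d$. The results
carry over to the Euclidean norm with an extra factor $\sqrt d$ in the
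approximation. We assume $n,m\ge2$ and $\eps\in(0,1]$, and note that
$\log_{1+\eps}x\le\eps^{-1}\log_2x$ for $x\ge1$. By repeating a vertex, we may
assume that input and query curves have at least two vertices.

The letter $D$ stands for either $\dF$ or $\ddF$. A \emph{$(c,\delta)$-near-neighbor
structure} receives $Q$ and returns either nothing or a stored curve within
distance $c\delta$ of $Q$. It must return a curve if some stored curve is within
distance $\delta$. When constructing one, we rescale so that $\delta=1$.

\subsection{Curves and matchings}

A \emph{subcurve} is the restriction of a curve to a closed parameter interval,
possibly a single point. In the discrete setting its ends must be vertices.
\emph{Cutting} a curve at a point produces two subcurves that share this point.
We write $Z_1\circ Z_2$ for the curve whose vertex sequence is that of $Z_1$
followed by that of $Z_2$. A function $g$ on curves is \emph{$\lambda$-Lipschitz}
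if $|g(X)-g(Y)|\le\lambda D(X,Y)$ for all $X,Y$. Besides the triangle inequality,
we need two standard facts, which also underlie~\cite{CHZ25,LW26}.

\begin{lemma}[Restriction and concatenation]\label{lem:basic}
\leavevmode
\begin{enumerate}
\item For every subcurve $X$ of $P$, some subcurve $Y$ of $Q$ has
$D(X,Y)\le D(P,Q)$.
\item If $X$ is cut into $X_1$ and $X_2$, then
$D(X,Z_1\circ Z_2)\le\max\{D(X_1,Z_1),D(X_2,Z_2)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim, keep the part of an optimal traversal during which $X$ is
traversed. For the second, run the two optimal traversals in succession. Between
them, wait at the cut point $x$ while moving from the end of $Z_1$ to the start
of $Z_2$. Both of these points are within the stated distance of $x$, and in the
continuous case so is the segment joining them, by convexity.
\end{proof}

\subsection{Tests and splits}

Let $S\subseteq\cP$ be nonempty. A \emph{test} is a nonnegative function $f$,
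defined on all curves, such that $|f(P)-f(Q)|\le4$ whenever $D(P,Q)\le1$. An
\emph{$\alpha$-split} of $S$ consists of a test $f$ and a number $\theta\ge1$ for
which the sets
\[
  S_+=\{P\in S:f(P)\ge\theta\},\qquad S_-=\{P\in S:f(P)<\theta+8\}
\]
are nonempty, have at most $(1-\alpha)|S|$ elements each, and satisfy
\begin{equation}\label{eq:split}
  |S_+|^{1+\eps}+|S_-|^{1+\eps}\le|S|^{1+\eps}.
\end{equation}
An \emph{$(\alpha,R)$-cluster} is a set of at least $\alpha|S|$ curves of $S$
that are within distance $R$ of one common curve. Lemmas~\ref{lem:split}
and~\ref{lem:tree} are Indyk's argument for $\ell_\infty$~\cite{Ind01}, with
tests in place of coordinates.

\begin{lemma}[Splitting]\label{lem:split}
Let $\alpha,\sigma\in(0,1/2]$, and let $\ell\ge1$ be an integer with
$\sigma^{(1+\eps)^\ell}\le\alpha$. Suppose that a test $f$ satisfies $f\ge1$ on
at most $\sigma|S|$ curves of $S$, and $f\ge1+8\ell$ on at least $\alpha|S|$ of
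them. Then $(f,1+8i)$ is an $\alpha$-split for some $i\in\{0,\dots,\ell-1\}$.
\end{lemma}

\begin{proof}
Let $a_i$ be the fraction of $S$ on which $f\ge1+8i$, so that
$\sigma\ge a_0\ge\dots\ge a_\ell\ge\alpha$. If $a_{i+1}<a_i^{1+\eps}$ held for
all $i<\ell$, we would get $a_\ell<\sigma^{(1+\eps)^\ell}\le\alpha$. So
$a_{i+1}\ge a_i^{1+\eps}$ for some $i<\ell$. For $\theta=1+8i$, the sets $S_+$
and $S_-$ form fractions $a_i\in[\alpha,1/2]$ and $1-a_{i+1}\in[1/2,1-\alpha]$ of
$S$. Finally,
$a_i^{1+\eps}+(1-a_{i+1})^{1+\eps}\le a_{i+1}+(1-a_{i+1})=1$.
\end{proof}

Call a test \emph{light} if it is at least $1$ on at most half of $S$. For an
integer $F\ge1$, put
\[
  t(F)=1+8\lceil\log_{1+\eps}\log_2(4F)\rceil .
\]

\begin{corollary}[Light tests]\label{cor:light}
Given at most $F$ light tests, either one of them yields a $1/(4F)$-split, or for
at least $3|S|/4$ curves of $S$ all of them have value less than $t(F)$.
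\end{corollary}

\begin{proof}
If some test is at least $t(F)$ on $|S|/(4F)$ or more curves, apply
Lemma~\ref{lem:split} with $\sigma=1/2$ and $\alpha=1/(4F)$. Otherwise take a
union bound.
\end{proof}

We obtain light tests from quantiles. The \emph{gaps} of a finite nonempty set
$G\subset\R$ are the components of $\R\setminus G$. For a gap $J$, let
$\depth_J(y)=\dist(y,\R\setminus J)$. This function is $1$-Lipschitz. It equals
$\dist(y,G)$ on $J$ and vanishes elsewhere.

\begin{lemma}[Quantiles]\label{lem:quantile}
Suppose that each curve of $S$ contributes between $1$ and $\mu$ real numbers,
where $\mu$ is an integer. By sorting them, one finds a nonempty set $G$ with at
most $2\mu$ elements and at most $2\mu$ gaps, such that each gap contains
contributions of at most $|S|/2$ curves.
\end{lemma}

\begin{proof}
Select every $(\lfloor|S|/2\rfloor+1)$-th entry of the sorted list. This selects
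at least one and fewer than $2\mu$ entries, and each gap contains at most
$\lfloor|S|/2\rfloor$ entries.
\end{proof}

\subsection{The search tree}

\begin{lemma}[Search tree]\label{lem:tree}
Suppose that an $\alpha$-split or an $(\alpha,R)$-cluster can be found in every
nonempty $S\subseteq\cP$. Then $\cP$ has a $(2R+1,1)$-near-neighbor structure
that is a tree with fewer than $2n^{1+\eps}$ nodes and depth
$O(\alpha^{-1}\log n)$. Each node stores one split or one curve of $\cP$. A query
follows one path, and at each node it compares one test with a positive threshold
or computes one distance. The sets $S$ processed during the construction have
total size $O(\alpha^{-1}n^{1+\eps}\log n)$.
\end{lemma}

\begin{proof}
Start with $S=\cP$. For a split $(f,\theta)$, recurse on $S_+$ and $S_-$. A query
$Q$ continues in $S_+$ if $f(Q)\ge\theta+4$, and in $S_-$ otherwise. Since $f$ is
a test, the chosen set contains every curve of $S$ within distance $1$ of $Q$.

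For a cluster $B$, store one curve $P_B\in B$, and recurse on $S\setminus B$
unless it is empty. The query returns $P_B$ if $D(Q,P_B)\le2R+1$. Otherwise no
curve of $B$ is within distance $1$ of $Q$, because $B$ has diameter at most
$2R$. The query then continues in the child, or returns nothing if there is none.
This proves correctness.

Every child has at most $(1-\alpha)|S|$ curves, which bounds the depth. By
induction, the subtree of $S$ has at most $2|S|^{1+\eps}-1$ nodes. At a split
this follows from~\eqref{eq:split}, and at a cluster from
$(|S|-1)^{1+\eps}\le|S|^{1+\eps}-1$. The same inequalities show that the sum of
$|S|^{1+\eps}$ over the nodes at any one depth is at most $n^{1+\eps}$, which
gives the last claim.
\end{proof}

\subsection{From a fixed radius to nearest neighbors}

The next reduction is due to Har-Peled, Indyk, and Motwani~\cite{HIM12}. We
include a proof of the form we use.

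\begin{lemma}[Radius search]\label{lem:radius}
For $c\ge1$, a $6c$-approximate nearest neighbor in $\cP$ can be found with
$O(\log(cn))$ queries to $(c,\delta)$-near-neighbor structures. These are built,
for various $\delta$, on subsets of $\cP$ of total size $O(n\log n\log(cn))$. The
subsets and radii are computed from the pairwise distances in polynomial time.
\end{lemma}

\begin{proof}
Keep one curve from each class of curves at distance zero. For a set $A$ of
$N\ge2$ curves, let $r$ be the least value such that joining all pairs at
distance at most $r$ creates a component of more than $N/2$ curves. The
\emph{outer child} of $A$ consists of one representative of each component. The
\emph{inner children} are the components obtained by joining only pairs at
distance less than $r$. Recurse on all children. Each child $A'$ has at most
$\lceil N/2\rceil$ curves, and $\sum_{A'}(|A'|-1)\le N-1$. Hence the depth is at
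most $\lceil\log_2n\rceil$, and the nonsingleton sets at one depth have total
size at most $2n$. On $A$, build structures for the radii $\delta_i=2^ir/(3c)$,
$0\le i\le I$, where $I$ is least with $\delta_I\ge n^2r$.

A query at a singleton returns its curve. At a larger set $A$ there are three
cases. If radius $\delta_0$ returns a curve $P$, then a nearest curve of $A$ is
within $2r/3$ of $P$, and we continue in the inner child containing $P$.
Otherwise, if radius $\delta_I$ returns nothing, then $Q$ is farther than $n^2r$
from $A$. Every curve is within $nr$ of its representative, so we continue in the
outer child and lose a factor of at most $1+1/n$. In the remaining case, query
all radii and stop with the answer for the least successful $i$. Since radius
$\delta_{i-1}$ failed, this answer is $2c$-approximate in $A$. The overall factor
is at most $2c(1+1/n)^n\le6c$.
\end{proof}

%======================================================================
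\section{Surrogate Dictionaries}\label{sec:dict}
%======================================================================

This section applies to both distances. Fix a nonempty set $S\subseteq\cP$, and
put
\[
  \ell=\lceil\log_{1+\eps}5\rceil,\qquad L=8\ell+3=O(1/\eps).
\]
The number $L$ is the additive loss of one round. It does not depend on $m$.

\subsection{Greedy selection}

A \emph{probe} is a nonnegative $1$-Lipschitz function on curves. The main
example is $D(\cdot,Z)$ for a fixed curve $Z$. For a finite set $\cC$ of probes,
write $\cC(X)=\min_{g\in\cC}g(X)$, with $\min\emptyset=\infty$.

A \emph{window rule} $\cX$ assigns to every curve $P$ a finite set $\cX(P)$ of
its subcurves, called windows. The rule is \emph{$R$-accurate} for a probe $g$
if, for every curve $P$ and every subcurve $X$ of $P$ with $g(X)<R$, some
$X'\in\cX(P)$ has $D(X,X')\le1$. In the discrete setting we will simply take all
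subcurves.

\begin{lemma}[Selection]\label{lem:select}
Let $R\ge1$. Let $\cX$ be $R$-accurate for all probes in $\cC$, with
$|\cX(P)|\le W$ for $P\in S$. Suppose that $K\ge\max\{2,WR\}$ and
$|\cC|\le K^4$. With $|S|K^{O(1)}$ operations and probe evaluations, one can find
either
\begin{enumerate}
\item a $K^{-5}$-split whose test is determined by $\cX$, $R$, and at most
$K^2+1$ probes of $\cC$, and is computed by evaluating these probes on all
windows; or
\item a set $\cZ\subseteq\cC$ with $|\cZ|\le K^2$ such that all but at most
$|S|/K$ curves $P\in S$ satisfy
\begin{equation}\label{eq:select}
  \min\{R,\cZ(X)\}\le\cC(X)+L\qquad\text{for every subcurve $X$ of $P$.}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For the current set $\cZ\subseteq\cC$, let $\varphi(X)=\min\{R,\cZ(X)\}$. This
function is $1$-Lipschitz and takes values in $[0,R]$. Define the \emph{gain} of
$g\in\cC$ on an arbitrary curve $P$ by
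\[
  f_g(P)=\max\bigl(\{0\}\cup\{\varphi(X)-g(X):X\in\cX(P)\}\bigr).
\]

\emph{The gain is a test.}
We first claim that every subcurve $X$ of $P$ satisfies
\begin{equation}\label{eq:gain}
  \varphi(X)-g(X)\le f_g(P)+2 .
\end{equation}
If $g(X)\ge R$, the left side is at most $0$. Otherwise some window is within
distance $1$ of $X$, and the claim follows because $\varphi-g$ is $2$-Lipschitz.
Now let $D(P,Q)\le1$ and $X\in\cX(P)$. Lemma~\ref{lem:basic} gives a subcurve $Y$
of $Q$ with $D(X,Y)\le1$. Applying~\eqref{eq:gain} to $Q$, we obtain
\[
  \varphi(X)-g(X)\le\varphi(Y)-g(Y)+2\le f_g(Q)+4 .
\]
Thus $f_g(P)\le f_g(Q)+4$, and by symmetry $f_g$ is a test.

\emph{The greedy process.}
Start with $\cZ=\emptyset$. While some $g\in\cC$ has $f_g\ge1$ on more than
$|S|/K$ curves of $S$, add $g$ to $\cZ$ and update $\varphi$ and all gains.
Consider
\[
  \Phi=\sum_{P\in S}\ \sum_{X\in\cX(P)}\varphi(X).
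\]
Initially $\Phi\le|S|WR\le|S|K$, and $\Phi$ is never negative. Adding $g$
replaces $\varphi$ by $\min\{\varphi,g\}$. No term increases, and each $P$ with
$f_g(P)\ge1$ has a term that drops by at least $1$. So each addition lowers
$\Phi$ by more than $|S|/K$, and the process stops with $|\cZ|\le K^2$.

\emph{The two outcomes.}
At termination, every $f_g$ is at least $1$ on at most $|S|/K$ curves. Suppose
that some $f_g$ is at least $1+8\ell$ on $K^{-5}|S|$ or more curves. Since
$(1+\eps)^\ell\ge5$, Lemma~\ref{lem:split} applies with $\sigma=1/K$ and
$\alpha=K^{-5}$, and gives the first outcome. Otherwise, all but at most
$|\cC|K^{-5}|S|\le|S|/K$ curves $P$ have $f_g(P)<1+8\ell$ for all $g\in\cC$. For
such a curve, \eqref{eq:gain} gives $\varphi(X)\le g(X)+L$ for all subcurves $X$
and all $g\in\cC$, which is~\eqref{eq:select}.

The process makes at most $K^2+1$ passes. Each examines at most $K^4$ probes on
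at most $|S|K$ windows, which gives the running time.
\end{proof}

\subsection{Dyadic concatenation}

Let $V$ be a finite set of points, called landmarks, and let $r\ge0$ and $H\ge1$
be integers. A curve is \emph{$(V,r,H)$-regular} if it can be cut into at most
$2^H$ consecutive subcurves, each within distance $r$ of a curve
$\langle u,v\rangle$ with $u,v\in V$. We allow $u=v$. From now on we identify a
curve $Z$ with the probe $D(\cdot,Z)$.

\begin{theorem}[Split or cluster]\label{thm:dict}
Suppose that at least half of the curves of $S$ are $(V,r,H)$-regular, and put
$R=r+HL+1$. Let $\cX$ be $R$-accurate for every curve with vertices in $V$, with
$|\cX(P)|\le W$ for $P\in S$. Let $K\ge\max\{|V|,WR,4H\}$. Then one can find a
$K^{-5}$-split or a $(K^{-5},R)$-cluster of $S$.

The procedure uses $|S|K^{O(1)}$ operations and distance computations between
subcurves of curves in $S$ and curves with at most $2^{H+1}$ vertices. A returned
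test has the form in Lemma~\ref{lem:select}, and its probes are curves with at
most $2^{H+1}$ vertices.
\end{theorem}

\begin{proof}
Let $\cZ_0=\{\langle u,v\rangle:u,v\in V\}$, so that $|\cZ_0|\le K^2$. For
$h=1,\dots,H$, apply Lemma~\ref{lem:select} to
\[
  \cC_h=\{Z_1\circ Z_2:Z_1,Z_2\in\cZ_{h-1}\},
\]
which has at most $K^4$ members. If it finds a split, stop. Otherwise let $\cZ_h$
be the selected set. It has at most $K^2$ members, each with $2^{h+1}$ vertices,
all in $V$.

Suppose that no split is found. At most $H|S|/K\le|S|/4$ curves
violate~\eqref{eq:select} in some round. So at least $|S|/4$ curves are regular
and satisfy~\eqref{eq:select} in all rounds. Let $P$ be one of them. We may
assume that it is cut into exactly $2^H$ pieces, by appending single-point pieces
at its last point, which is within $r$ of a landmark. We claim that
\[
  \cZ_h(X)\le r+hL
  \qquad\text{whenever $X$ consists of $2^h$ consecutive pieces.}
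\]
For $h=0$ this is regularity. For $h\ge1$, cut $X$ into two halves of $2^{h-1}$
pieces. The induction hypothesis and Lemma~\ref{lem:basic} give
$\cC_h(X)\le r+(h-1)L$. By~\eqref{eq:select}, $\min\{R,\cZ_h(X)\}\le r+hL$. Since
$r+hL<R$, the claim follows.

Taking $h=H$ shows that at least $|S|/4$ curves are within distance $R$ of a
member of $\cZ_H$. Some member therefore has at least
$|S|/(4K^2)\ge K^{-5}|S|$ curves within distance $R$. We find it by computing all
distances between $S$ and $\cZ_H$.
\end{proof}

The procedure never needs to know how the regular curves are cut. It remains to
supply landmarks and a window rule for each of the two distances.

%======================================================================
\section{Continuous Fr\'echet Data Structure}\label{sec:cont}
%======================================================================

In this section $D=\dF$, the dimension $d$ is fixed, and hidden constants,
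including those in exponents, may depend on $d$. We first treat a fixed radius.

\begin{theorem}[Continuous near neighbor]\label{thm:cont-near}
For every $\delta>0$, the set $\cP$ has a deterministic $(c,\delta)$-near-neighbor
structure under $\dF$ with $c=O(\eps^{-1}\log m)$. It occupies
$(m/\eps)^{O(1)}n^{1+\eps}$ space, is built in $(m/\eps)^{O(1)}n^{1+\eps}\log^2n$
time, and answers a query with $k$ vertices in $(km/\eps)^{O(1)}\log n$ time.
\end{theorem}

Fix a nonempty $S\subseteq\cP$, and set $F=3d(4m)^d$ and $t=t(F)$.

\subsection{Bends}

The following quantity measures how far a curve is from moving along a segment:
\[
  \bend(X)=\max_{a\le b\le c}\ \dist\bigl(X(b),\overline{X(a)X(c)}\bigr).
\]
It vanishes on subcurves of a single edge, and it cannot increase when we pass to
a subcurve. It is $2$-Lipschitz, since a traversal of width $w$ carries three
ordered points to three ordered points and moves each by at most $w$.

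\begin{lemma}[Chords]\label{lem:chord}
A polygonal curve $X$ from $u$ to $v$ satisfies
$\dF(X,\langle u,v\rangle)\le2\bend(X)$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_s$ be the vertices of $X$, where we may assume $s\ge2$. Put
$\beta=\bend(X)$ and $e(\lambda)=u+\lambda(v-u)$ for $\lambda\in[0,1]$. Choose
$\pi_i$ with $\norm{x_i-e(\pi_i)}\le\beta$, and let $\lambda_i$ be least with
$\norm{x_i-e(\lambda_i)}\le2\beta$. For $h\le i$, the vertex $x_h$ is within
$\beta$ of a point $u+\xi(x_i-u)$ with $\xi\in[0,1]$. That point is within
$\beta$ of $e(\xi\pi_i)$, so $\lambda_h\le\pi_i$.

Hence $\lambda_i'=\max_{h\le i}\lambda_h$ lies in $[\lambda_i,\pi_i]$, and
convexity gives $\norm{x_i-e(\lambda'_i)}\le2\beta$. The sequence $\lambda'_i$ is
nondecreasing and starts at $0$. Replace its last term by $1$, which is allowed
because $x_s=v$. Matching $x_i$ to $e(\lambda_i')$ and interpolating linearly
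proves the lemma.
\end{proof}

\subsection{Continuous landmarks}

We mark points on the curves of $S$ in $d$ stages. The \emph{$1$-marks} of
$P\in S$ are its vertices. For $j=1,\dots,d$, apply Lemma~\ref{lem:quantile} to
the $j$-th coordinates of the $j$-marks, and call the resulting set $G_j$. Put
\[
  \Gamma_j=\{g-2t,\ g+2t:g\in G_j\}.
\]
The \emph{$(j+1)$-marks} of $P$ are its $j$-marks together with the points where
an edge of $P$ meets a hyperplane $\{x:x_j=\gamma\}$, $\gamma\in\Gamma_j$, that
does not contain this edge. If a curve has at most $\mu_j$ marks at stage $j$, it
has at most $\mu_j+4\mu_j(m-1)\le4m\mu_j$ at the next stage. We may thus take
$\mu_j=m(4m)^{j-1}$, and $G_j$ has at most $(4m)^j$ elements and at most $(4m)^j$
gaps. The landmarks are
\[
  V=G_1\times\dots\times G_d,\qquad |V|\le\nu:=(4m)^{d^2}.
\]

Marks are not stable under small changes of a curve, so we detect them through
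Lipschitz functions. Let $I_j(X)$ be the interval of values taken by the $j$-th
coordinate on a curve $X$. Define $\kappa_1=\bend$ and
\[
  \kappa_{j+1}(X)=\max\Bigl\{\kappa_j(X),\
  \max_{\gamma\in\Gamma_j}
  \min\{\max I_j(X)-\gamma,\ \gamma-\min I_j(X)\}\Bigr\}.
\]
Each $\kappa_j$ is nonnegative and $2$-Lipschitz, and cannot increase when we
pass to a subcurve. For $j\le d$ and each gap $J$ of $G_j$, define three
functions of a curve $P$. The first is
\[
  f_{j,J}(P)=\max_{X\text{ subcurve of }P}\
  \min\Bigl\{\kappa_j(X),\ \min_{y\in I_j(X)}\depth_J(y)\Bigr\},
\]
where the maximum exists by compactness. The other two apply $\depth_J$ to the
$j$-th coordinate of the first and of the last vertex of $P$. Altogether there
are at most $F$ functions.

\begin{lemma}[Landmark tests]\label{lem:cont-tests}
These functions are light tests. For a curve $Q$ with $k$ vertices and
$\theta>0$, one can decide in $(km)^{O(1)}$ time whether a given one of them is
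at least $\theta$ on $Q$.
\end{lemma}

\begin{proof}
The endpoint functions are $1$-Lipschitz, and $f_{j,J}$ is $2$-Lipschitz by
Lemma~\ref{lem:basic}. So all are tests.

Let $X$ be a subcurve of $P\in S$ with $\kappa_j(X)>0$. We claim that $X$
contains a $j$-mark. This is clear if it contains a vertex of $P$. Otherwise $X$
lies in one edge and $\bend(X)=0$. Then $X$ has points strictly on both sides of
a hyperplane $x_i=\gamma$ with $i<j$ and $\gamma\in\Gamma_i$, and the crossing
point is a $j$-mark. Consequently, if one of the three functions for $(j,J)$ is
positive on $P$, then $P$ has a $j$-mark whose $j$-th coordinate lies in $J$. By
Lemma~\ref{lem:quantile}, this holds for at most half of $S$.

The endpoint functions are evaluated directly. To decide whether
$f_{j,J}(Q)\ge\theta$, note that $\{x:\depth_J(x_j)\ge\theta\}$ is empty, a
closed slab, or a closed halfspace. The curve $Q$ has at most $k$ maximal
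subcurves inside it, and it suffices to check whether $\kappa_j\ge\theta$ on one
of these. The condition $\bend\ge\theta$ is a disjunction, over triples of edges,
of semialgebraic conditions of constant size. The other terms of $\kappa_j$ are
read from the coordinate ranges.
\end{proof}

Call $P\in S$ \emph{typical} if all these tests are less than $t$ on $P$.

\begin{lemma}[Bends lie near landmarks]\label{lem:bend-landmark}
If $X$ is a subcurve of a typical curve $P$ and $\bend(X)\ge t$, then some point
of $X$ is within distance $3t$ of $V$.
\end{lemma}

\begin{proof}
We construct nested subcurves $X=X_1\supseteq\dots\supseteq X_{d+1}$ and values
$g_j\in G_j$ such that
\[
  \kappa_j(X_j)\ge t,\qquad I_j(X_{j+1})\subseteq[g_j-3t,g_j+3t].
\]
Suppose that $X_j$ has been constructed. If $I_j(X_j)$ had distance at least $t$
from $G_j$, it would lie in one gap $J$, and we would have $f_{j,J}(P)\ge t$. So
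$I_j(X_j)$ meets $(g_j-t,g_j+t)$ for some $g_j\in G_j$.

If $I_j(X_j)\subseteq[g_j-3t,g_j+3t]$, take $X_{j+1}=X_j$ and use
$\kappa_{j+1}\ge\kappa_j$. Otherwise $I_j(X_j)$ contains $[g_j+t,g_j+3t]$ or
$[g_j-3t,g_j-t]$. By continuity, $X_j$ has a subcurve $X_{j+1}$ whose $j$-th
coordinate ranges over exactly this interval. The midpoint of the interval
belongs to $\Gamma_j$, so $\kappa_{j+1}(X_{j+1})\ge t$.

Every point of $X_{d+1}$ is within $3t$ of the landmark $(g_1,\dots,g_d)$.
\end{proof}

\begin{lemma}[Typical curves are regular]\label{lem:cont-regular}
Every typical curve $P$ is $(V,5t,H)$-regular, where
$H=\lceil\log_2(2m\nu)\rceil$.
\end{lemma}

\begin{proof}
Let $U$ be the union of the closed balls of radius $3t$ around the landmarks. By
the endpoint tests, both ends of $P$ lie in $U$. Whenever an edge of $P$ meets
one of these balls, cut $P$ at both ends of the corresponding parameter interval.
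This produces at most $2m\nu$ pieces, all with endpoints in $U$. Each piece
either lies in one ball or avoids $U$ except at its two ends.

A piece in the ball around $v$ is within $3t$ of $\langle v,v\rangle$. For a
piece $X$ of the other kind, Lemma~\ref{lem:bend-landmark} shows that every
subcurve of $X$ that omits both ends has bend less than $t$. By continuity,
$\bend(X)\le t$. By Lemma~\ref{lem:chord}, $X$ is within $2t$ of its chord. The
chord is within $3t$ of a segment between two landmarks.
\end{proof}

\subsection{Completing the continuous data structure}

Set $R=5t+HL+1$. This is an integer, and $R=O(\eps^{-1}\log m)$.

\paragraph{Windows.}
Let $P$ be any curve. For each edge of $P$ and each $v\in V$, the part of the
edge within distance $R$ of $v$ is empty or a segment of length at most $2R$.
Divide each such part evenly by $2R+1$ points, including its ends. Let $\cX(P)$
consist of all subcurves that start and end at division points. Then
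$|\cX(P)|\le(3R\nu|P|)^2$, where $|P|$ is the number of vertices.

This rule is $R$-accurate for every curve $Z$ with vertices in $V$. Indeed, if
$\dF(X,Z)<R$, then both ends of $X$ are within $R$ of landmarks. Extend $X$
backward and forward along the corresponding edges to the nearest division
points. Each extension is a segment of length at most $1$, so the resulting
window is within distance $1$ of $X$.

\begin{proof}[Proof of Theorem~\ref{thm:cont-near}]
Put $W=(3R\nu m)^2$ and $K=\max\{\nu,WR,4H,4F\}=(m/\eps)^{O(1)}$. Given $S$,
construct the landmarks and their tests. By Corollary~\ref{cor:light} and
Lemma~\ref{lem:cont-tests}, either we find a $1/(4F)$-split, or at least
$3|S|/4$ curves are typical. In the latter case Lemma~\ref{lem:cont-regular} lets
us apply Theorem~\ref{thm:dict}. In all cases we obtain a $K^{-5}$-split or a
$(K^{-5},R)$-cluster.

The dictionary curves have at most $2^{H+1}=m^{O(1)}$ vertices, and Fr\'echet
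distances are computable in polynomial time~\cite{AG95}. So processing $S$ takes
$(m/\eps)^{O(1)}|S|\log n$ time, including the sorting. Each test is stored in
$(m/\eps)^{O(1)}$ space, together with the sets $G_j$ of its node. On a query
with $k$ vertices it can be compared with a threshold in $(km/\eps)^{O(1)}$ time.
Lemma~\ref{lem:tree} with $\alpha=K^{-5}$ now gives the theorem, with $c=2R+1$.
\end{proof}

\begin{theorem}[Continuous nearest neighbor]\label{thm:cont-main}
Let $\cP$ be a set of $n$ polygonal curves with at most $m$ vertices in fixed
dimension, and let $\eps\in(0,1]$. In deterministic polynomial time one can build
a structure of size $(m/\eps)^{O(1)}n^{1+\eps}\log^2n$ that, for any query curve
with $k$ vertices, returns an $O(\eps^{-1}\log m)$-approximate nearest neighbor
under $\dF$ in $(km/\eps)^{O(1)}\log^2n$ time.
\end{theorem}

\begin{proof}
Use Theorem~\ref{thm:cont-near} in Lemma~\ref{lem:radius}. The subsets $A$ of
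that lemma satisfy
$\sum|A|^{1+\eps}\le n^\eps\sum|A|=O(n^{1+\eps}\log n\log(cn))$. The factor
$\log c$ is absorbed in $(m/\eps)^{O(1)}$.
\end{proof}

%======================================================================
\section{Discrete Fr\'echet Data Structure}\label{sec:disc}
%======================================================================

Now let $D=\ddF$. The dimension is arbitrary, and all hidden constants in this
section are absolute.

\begin{theorem}[Discrete near neighbor]\label{thm:disc-near}
For curves in $\ell_\infty^d$ and every $\delta>0$, the set $\cP$ has a
deterministic $(c,\delta)$-near-neighbor structure under $\ddF$ with
$c=O(\eps^{-1}\log(md))$. It occupies $(md/\eps)^{O(1)}n^{1+\eps}$ space, is
built in $(md/\eps)^{O(1)}n^{1+\eps}\log^2n$ time, and answers a query with $k$
vertices in $(kmd/\eps)^{O(1)}\log n$ time.
\end{theorem}

We take all subcurves as windows. This rule is $R$-accurate for every probe and
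every $R$, and it has at most $W=m^2$ windows on a data curve. By appending zero
coordinates, we assume that $d$ is a power of two.

\subsection{Discrete landmarks}

A product of $d$ quantile sets would have size exponential in $d$. We avoid this
by applying the selection lemma to blocks of coordinates. Set
\[
  t=t(2md),\qquad r=t+L\log_2d,\qquad K_0=\max\{8md,\ m^2(r+1)\}.
\]

\begin{lemma}[Landmarks for vertices]\label{lem:disc-landmarks}
For a nonempty $S\subseteq\cP$, one can find in $K_0^{O(1)}|S|\log n$ time either
a $K_0^{-5}$-split, or a set $V$ of at most $K_0^2$ points such that at least
half of the curves of $S$ have all their vertices within distance $r$ of $V$. A
returned test takes $K_0^{O(1)}$ space and is evaluated on a curve with $k$
vertices in $(kK_0)^{O(1)}$ time.
\end{lemma}

\begin{proof}
For each coordinate $j$, apply Lemma~\ref{lem:quantile} to the $j$-th coordinates
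of the vertices, and call the result $V_{\{j\}}$. For each gap $J$ of this set,
consider the maximum of $\depth_J(p_j)$ over the vertices $p$ of a curve. These
at most $2md$ functions are $1$-Lipschitz and light. By
Corollary~\ref{cor:light}, either we find a $1/(8md)$-split and stop, or at least
$3|S|/4$ curves satisfy $\dist(p_j,V_{\{j\}})\le t$ for all their vertices $p$
and all $j$.

Next process the dyadic intervals $I\subseteq\{1,\dots,d\}$ with $|I|\ge2$ in
order of increasing length. Write $p_I$ for the projection of $p$ to the
coordinates in $I$, and let $I',I''$ be the halves of $I$. For
$z\in V_{I'}\times V_{I''}$, let $g_z(X)=\norm{x_I-z}$, where $x$ is the first
vertex of $X$. This is a probe, because every traversal pairs the first vertices.
Apply Lemma~\ref{lem:select} to these probes, with $r+1$ in place of $R$ and
$K_0$ in place of $K$. Stop if it finds a split. Otherwise let $V_I$ be the set
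of selected points. Inductively each $V_I$ has at most $K_0^2$ points, so each
call has at most $K_0^4$ probes, as required.

The $d-1$ calls have at most $d|S|/K_0\le|S|/4$ exceptional curves in total. So
at least half of $S$ passes the coordinate tests and is never exceptional. Let
$p$ be a vertex of such a curve. We claim that
\[
  \dist(p_I,V_I)\le t+L\log_2|I|
\]
for every dyadic $I$. This holds for $|I|=1$. If it holds for both halves of $I$,
then $p_I$ is within $t+L(\log_2|I|-1)$ of $V_{I'}\times V_{I''}$, since the norm
is $\ell_\infty$. Apply~\eqref{eq:select} to the subcurve $\langle p\rangle$. The
resulting bound is less than the cap $r+1$, so the claim holds for $I$. We return
$V=V_{\{1,\dots,d\}}$. The resource bounds follow from Lemma~\ref{lem:select}.
\end{proof}

\subsection{Completing the discrete data structure}

\begin{proof}[Proof of Theorem~\ref{thm:disc-near}]
Put $H=\lceil\log_2m\rceil$, $R=r+HL+1$, and $K=\max\{K_0^2,m^2R,4H\}$. Then
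$R=O(\eps^{-1}\log(md))$ and $K=(md/\eps)^{O(1)}$. Given $S$, run
Lemma~\ref{lem:disc-landmarks}. If it returns landmarks, then at least half of
$S$ is $(V,r,H)$-regular, as we see by cutting each curve into its pairs of
consecutive vertices. Theorem~\ref{thm:dict} then applies.

In all cases we find a $K^{-5}$-split or a $(K^{-5},R)$-cluster in
$K^{O(1)}|S|\log n$ time. The dictionary curves have at most $4m$ vertices, so
every test takes $K^{O(1)}$ space and is evaluated on a query in $(kK)^{O(1)}$
time~\cite{EM94}. Lemma~\ref{lem:tree} gives the theorem, with $c=2R+1$.
\end{proof}

\begin{theorem}[Discrete nearest neighbor]\label{thm:disc-main}
Let $\cP$ be a set of $n$ sequences of at most $m$ points in $\ell_\infty^d$, and
let $\eps\in(0,1]$. In deterministic polynomial time one can build a structure of
size $(md/\eps)^{O(1)}n^{1+\eps}\log^2n$ that, for any query with $k$ vertices,
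returns an $O(\eps^{-1}\log(md))$-approximate nearest neighbor under $\ddF$ in
$(kmd/\eps)^{O(1)}\log^2n$ time.

For sequences in a finite metric space $\mathcal M$, the factor is
$O(\eps^{-1}\log m)$, and the same resource bounds hold with $|\mathcal M|$ in
place of $d$.
\end{theorem}

\begin{proof}
The first statement follows from Theorem~\ref{thm:disc-near} and
Lemma~\ref{lem:radius}, as in Theorem~\ref{thm:cont-main}. For the second, note
that in the discrete case Lemmas~\ref{lem:tree} and~\ref{lem:radius} and all of
Section~\ref{sec:dict} use only that the vertices lie in a metric space. Every
data curve is $(\mathcal M,0,\lceil\log_2m\rceil)$-regular, so
Theorem~\ref{thm:dict} applies directly with $V=\mathcal M$ and $r=0$.
\end{proof}

%======================================================================
\section{Discussion}\label{sec:discussion}
%======================================================================

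In fixed dimension, our approximation factor is the sum of two terms. Finding the
landmarks costs $O(\eps^{-1}\log\log m)$, as in Indyk's structure for
$\ell_\infty^m$. Each of the $O(\log m)$ rounds of concatenation then costs
$O(1/\eps)$. The second term is therefore all that separates our bound from the
bound for $\ell_\infty^m$.

Concatenating $b$ surrogates at a time would reduce the number of rounds by a
factor $\log b$. It would also raise the number of candidates to $K^{2b}$, and
Lemma~\ref{lem:split} would then need $\Theta(\eps^{-1}\log b)$ thresholds per
round. The two effects cancel, so a smaller factor seems to need a different way
of selecting surrogates.

\begin{openproblem}
Is there a nearest-neighbor structure for the Fr\'echet distance with factor
$(\log\log m)^{O(1)}$, space $(nm)^{O(1)}$, and query time $(km\log n)^{O(1)}$?
\end{openproblem}

Two quantitative questions also remain. The query time is far from linear in the
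curve lengths. In addition, its exponent for the continuous distance grows with
$d$, because each stage of the landmark construction multiplies the number of
marks.

\paragraph{Relation to recent work.}
For a single pair of curves, van der Horst and Ophelders~\cite{vdHO26} obtained
factors arbitrarily close to $3$ in strongly subquadratic time. Huang, Wang, and
Zhang~\cite{HWZ26} obtained a constant factor in near-linear time, using a
recursively built index on the subcurves of one curve. These algorithms speed up
each comparison in a scan of $\cP$. Our structure reduces the number of
comparisons to $m^{O(1)}\log^2n$, and it does not rely on their results.

\end{document}
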